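\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mytheorem}{Theorem}[subsection]
\newtheorem{corollary}[mytheorem]{Corollary}
\newtheorem{lemma}[mytheorem]{Lemma}
\newtheorem{proposition}[mytheorem]{Proposition}

\def\FF{{\mathbb F}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cW{{\mathcal W}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\et}{{\mathrm{et}}}
\newcommand{\tc}{\tilde c}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\coh}{H}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
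\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title[Elliptic curves with a point of order two]{The Birch and Swinnerton-Dyer conjecture for almost all elliptic curves with a point of order two in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a power $q$ of $2$ and order by naive height the elliptic curves over $\FF_q(t)$ with a rational point of order two. We show that half of them have analytic rank $0$ and half have analytic rank $1$. Hence $100\%$ of them satisfy the full Birch and Swinnerton-Dyer conjecture. Their average rank is $1/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper establishes the rank distribution conjecture, and the conjecture of Birch and Swinnerton-Dyer outside a set of density zero, for the elliptic curves with a point of order two over a rational function field of characteristic two. Let $q$ be any power of $2$ and put $K:=\FF_q(t)$. An elliptic curve over $K$ with a rational point of order two has an equation
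\begin{equation}\label{e:family}
B_{h,a,g}\colon\quad y^2+hxy=x^3+ax^2+gx,\qquad h,a,g\in\FF_q[t],\quad gh\neq0 .
\end{equation}
Every ordinary elliptic curve over $K$ is $K$-isogenous to such a curve, by its relative Frobenius. Let $\cE_d$ be the set of triples $(h,a,g)$ as in \eqref{e:family} with degrees at most $d$, $2d$, $4d$ respectively. Here is the main result.

\begin{theorem}\label{t:main}
Keep $q$ fixed and let $d\to\infty$.
\begin{enumerate}
\item The proportion of triples in $\cE_d$ with $\ord_{s=1}L(B_{h,a,g},s)=r$ tends to $1/2$ for $r=0$ and for $r=1$.
\item For a proportion tending to $1$, the Tate--Shafarevich group of $B_{h,a,g}$ is finite and the Birch and Swinnerton-Dyer conjecture holds, including the formula for the leading coefficient.
\item The averages over $\cE_d$ of the analytic rank and of the Mordell--Weil rank tend to $1/2$.
\end{enumerate}
\end{theorem}

The bound on the analytic rank is Theorem \ref{t:rank}, and the proof is completed in \S\ref{su:end}.

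\subsubsection{The result in context}
Lai, Longhi, Tan and Trihan \cite{LLTT} proved the Iwasawa Main Conjecture for semistable abelian varieties over the constant $\ZZ_p$-extension of a function field of characteristic $p$; see \cite{TTT} for ramified extensions. Their leading term formulas assume either the Birch and Swinnerton-Dyer conjecture or the finiteness of a generalized Euler characteristic, which says that Frobenius has no nontrivial Jordan block at the eigenvalue $1$. Our proof excludes both a second Selmer class and such a Jordan block for almost all curves \eqref{e:family}. These curves are not semistable, and their additive places drive the argument.

Goldfeld and Katz--Sarnak predicted that ranks $0$ and $1$ each occur half of the time in natural families. For the quadratic twists of a fixed curve over $\QQ$, Smith proved this for the $2^\infty$-Selmer corank \cite{Sm17,Sm25}, and the analytic version has been announced in \cite{OA}. Over function fields there are results in which $q$ tends to infinity \cite{FLR,EL}, or is large in terms of the Selmer moment considered \cite{LL}. For fixed $q$, and families in which the $j$-invariant varies, there are upper bounds for the average rank \cite{dJ,HLN,Ach}. We know of no earlier proof of the prediction, over a fixed global field, for the elliptic curves with a given torsion subgroup ordered by naive height.

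The scope of the theorem is limited in two ways. The method is special to characteristic two. Also, although \eqref{e:family} meets every ordinary isogeny class, it is a thin subset of the space of all Weierstrass equations, and we prove nothing about that larger space.

\subsubsection{The method}
Changing $a$ is a quadratic twist which is ramified only at poles of $a/h^2$ and does not raise the height. We replace $B_{h,a,g}$ by its quotient $E$ by $(0,0)$. At a simple prime factor of $h$, the image of $E$ in the flat cohomology of $E[2]$ turns out to be the same for one third of these twists (Lemma \ref{l:constant}). Almost all of $\cE_d$ is therefore covered by large product sets on which $\Sel_2(E/K)$ is constant. On such a set the $2^N$-Selmer group over the $N$th layer of the constant $\ZZ_2$-extension is governed by a skew-hermitian matrix, and Theorem \ref{t:equi} shows that this matrix is equidistributed.

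The use of cubes of twists is due to Smith \cite{Sm17}, and the sum over four twists in \S\ref{ss:four} is modelled on \cite{Sm16}. The description of Selmer groups by Lagrangians and random alternating matrices comes from \cite{PR,BKLPR}. Here the ramified primes do not move. Equidistribution comes instead from Weil's bound in the residue of the twist at a single prime.

\section{Flat cohomology of ordinary elliptic curves}

\subsubsection{The curves}
All cohomology is flat cohomology, and $\Tr$ is the trace from a finite field to $\FF_2$. Let $F$ be a local or global field of characteristic $2$, let $\wp(x)=x^2+x$, and fix a non-square $b\in F$. For $f\in F$ put
$$E_f\colon y^2+xy=x^3+fx^2+b,\qquad B_f\colon y^2+xy=x^3+fx^2+bx .$$
The curve \eqref{e:family} is $B_f$ with $b=g/h^4$ and $f=a/h^2$. If $\wp(s)=f+f'$, then $y\mapsto y+sx$ identifies $E_f$ with $E_{f'}$ over $F(s)$, and the other choice of $s$ changes this map by $-1$. So $M:=E_f[2]$ does not depend on $f$. We have $M(F)=0$ and an exact sequence
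$$0\lra\langle b\rangle\lra F^\times/F^{\times2}\overset{\iota}{\lra}\coh^1(F,M)\xrightarrow{\ x\mapsto x^{\et}\ }F/\wp F .$$
The curve $B_f$ is the Frobenius twist of $E_f$. The Verschiebung $V\colon B_f\to E_f$ has kernel generated by $T=(0,0)$, and $B_f[2]=\mu_2\times\ZZ/2$. We recall the descent formulas (see \cite{Kr77}). The Kummer map of $B_f$ is $(\alpha,\beta)$, where
$$\alpha(P)=x(P),\qquad \alpha(T)=b,\qquad \beta(P)=x(P)+f .$$
The Kummer class of $V(P)$ is $\iota\alpha(P)$. The Kummer class of a point $(x,y)$ of $E_f$ has \'etale part
\begin{equation}\label{e:etale} x+f\equiv b/x^2 \pmod{\wp F}. \end{equation}

\subsection{The cohomology}

\subsubsection{Duality}
For $F$ local, $\coh^1(F,E_f[2^n])$ is self-dual under a symmetric pairing $\langle\ ,\ \rangle$ with values in $\ZZ/2^n$. The Kummer classes form a compact open subgroup which is Lagrangian, that is, equal to its annihilator \cite[III.6, III.7]{ADT}. For $n=1$ we call this subgroup $\cK_f$. We have
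$$\langle x,\iota\delta\rangle=[x^{\et},\delta):=\Tr\Res(x^{\et}\dlog\delta),$$
and $\cK_f^{\et}$ is the annihilator of $\alpha(B_f(F))$.

For $F$ global, the image of $\coh^1(F,E_f[2^n])$ in the restricted product of the local groups is discrete and Lagrangian \cite{Ces}. We refer to this as global duality.

\begin{lemma}\label{l:exact}
\begin{enumerate}
\item On iterated extensions $A$ of copies of $M$, the functor $\coh^1(F,A)$ is exact and satisfies Galois descent. If $F$ is global, localization at any one place is injective.
\item If $F$ is local, the pairing on $\coh^1(F,M)$ is alternating.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\coh^0$ vanishes over every separable extension. This gives descent and, by duality, the vanishing of the local $\coh^2$. A global class in $\coh^1(F,M)$ becomes $\iota\delta$ over a finite separable extension. If it is trivial at some place, then $\delta$ or $b\delta$ is a square in a completion, hence a square. So localization is injective, first for $M$ and then for $A$. The Poitou--Tate sequence now shows that the global $\coh^2$ vanishes. This proves (1).

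Write $\langle x,x\rangle=\langle x,\theta\rangle$. The class $\theta$ annihilates the image of $\iota$, so $\theta=\iota\delta$. It also annihilates every $\cK_f$. For $u\neq0$ the point $(1/u,0)$ lies on some $E_f$, so $[bu^2,\delta)=0$ by \eqref{e:etale}. Hence $b\dlog\delta$ is exact, and $\dlog\delta=w^2\dlog b$ for some $w\in F$. Applying the Cartier operator gives $w=w^2$. Thus $\theta=0$.
\end{proof}

In particular, for compact open local conditions $\cS_w$, almost all of them Kummer, the cokernel of $\coh^1(F,E_f[2^n])\to\bigoplus_w\coh^1(F_w,E_f[2^n])/\cS_w$ is dual to the Selmer group defined by the $\cS_w^\perp$. The next lemma goes back to Kramer \cite{Kr81}.

\begin{lemma}\label{l:norm}
Let $F$ be local and let $F'=F(\wp^{-1}(f+f'))$ be a quadratic field extension. The norms from $E_f(F')$ have image $\cK_f\cap\cK_{f'}$. If $\cK_f=\cK_{f'}$, a class in $\coh^1(F,M)$ which becomes Kummer over $F'$ lies in $\cK_f$.
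\end{lemma}

\begin{proof}
Corestriction gives one inclusion. If $P\in E_f(F)$ and $P'\in E_{f'}(F)$ have the same class, then $P+P'=2Q$ in $E_f(F')$. The norm of $Q$ is $P$, as there is no $2$-torsion. The last claim follows because restriction is adjoint to corestriction.
\end{proof}

\subsubsection{Four twists}\label{ss:four}
Suppose $f_1+f_2+f_3+f_4=0$. Identify the $E_{f_j}$ over a separable closure by roots $s_j$ of $\wp(s_j)=f_j$ with $\sum s_j=0$. On the fibre product of the $E_{f_j}[4]$ over $M$, the map $(P_j)\mapsto\sum P_j$ takes values in $M$. It is unchanged by an even number of sign changes, so it is defined over $F$. Therefore classes $z_j\in\coh^1(F,E_{f_j}[4])$ with a common image in $\coh^1(F,M)$ determine a class
$$D(z)\in\coh^1(F,M).$$
It has the following two properties.
\begin{enumerate}
\item[(D1)] If all $s_i+s_j$ lie in $F$, then $D(z)$ is the $2$-torsion class $z_1-z_2-z_3+z_4$.
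\item[(D2)] If $F$ is local, the four curves have good reduction and the $z_j$ are Kummer, then $D(z)$ is Kummer.
\end{enumerate}
For (D2), note that the construction extends over $\cO_F$, and that the Kummer classes are those coming from $\cO_F$.

\subsection{The additive places}\label{su:additive}
Let $F=k((\pi))$ with $|k|>2$, and suppose
\begin{equation}\label{e:normal}
b=\pi^{-4}(1+\lambda\pi+\cdots),\qquad f\equiv c/\pi+f_0\pmod{\wp F},\qquad \tc:=c+\lambda\neq0,
\end{equation}
with $c,f_0\in k$. We call $c$ the residue of the class of $f$. For a unit $\delta=\delta_0+\delta_1\pi+\cdots$ put $\partial\delta=\delta_1/\delta_0$. Define the additive polynomial
$$\xi_c(s):=s+(1+c)s^2+\tc s^4 .$$
We have $\xi_c(1)=\lambda$. If $\xi_c(e)=0$, expanding the right hand side shows that
\begin{equation}\label{e:identity}
\tc e^2\,\xi_c(s)=\wp\big(\tc e\,s(s+e)\big).
\end{equation}

\begin{lemma}\label{l:descent}
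The group $\alpha(B_f(F))$ consists of the classes of the units $\delta$ with $\partial\delta\in\xi_c(k)$. For every $P\in B_f(F)$ there is $s\in k$ such that $\partial\alpha(P)=\xi_c(s)$ and $\beta(P)$ has at most a simple pole, with residue $\xi_c(s)+\tc s^2$. The classes in $\cK_f^{\et}$ are those with at most a simple pole and with residue $\tc e^2$ for some root $e\in k$ of $\xi_c$.
\end{lemma}

\begin{proof}
Use the model $y^2+\pi xy=x^3+(c\pi+f_0\pi^2)x^2+\pi^4bx$. If $x(P)$ has a pole, the expansion of $x$ on the formal group shows that $x(P)$ is a square times $1+O(\pi^2)$. Also $\beta(P)\equiv\pi^2b/x(P)$ is integral. So $s=0$ works. The points with $x(P)\equiv0\bmod\pi$ are the translates of these by $T$, and $s=1$ works for them.

A unit $x=w^2+x_1\pi+x_2\pi^2+\cdots$, with $w\in k^\times$, is an abscissa exactly when $(x+c\pi+\pi^4b/x)\pi^{-2}+f_0\in\wp F$. On the polar part this says
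$$x_1(1+w^{-4})=w+w^{-1}+c+\lambda w^{-2}.$$
Since $\tc\neq0$, we have $w\neq1$. Put $s=(1+w)^{-1}$. The equation becomes $\partial x=\xi_c(s)$, and $\beta(P)$ has residue $w+x_1+c=\xi_c(s)+\tc s^2$.

There remains a trace condition on the constant term, in which $x_2$ has the nonzero coefficient $1+w^{-4}$. Multiplying $x$ by a square changes $w$ and $x_2$ at will and preserves $\partial x$. So every unit $\delta$ with $\partial\delta=\xi_c(s)$ and $s\neq0,1$ lies in the image of $\alpha$. Such $s$ generate $k$, and the first two claims follow. The third follows by duality, because the $\tc e^2$ form the annihilator of $\xi_c(k)$, by \eqref{e:identity} and counting.
\end{proof}

Call $c\neq\lambda$ \emph{admissible} if $\xi_c$ is bijective on $k$. This means that the cubic $\xi_c(s)/s$ is irreducible, so it persists over extensions of $2$-power degree. Let $F'=k'((\pi))$ be the unramified quadratic extension and put
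$$\cK:=\{x\in\coh^1(F,M):\ x|_{F'}\in\iota(\cO_{F'}^\times)\}.$$
If $x|_{F'}=\iota\delta$, let $\partial x$ be the class of $\partial\delta$ in $k'/\FF_2\lambda$.

\begin{lemma}\label{l:constant}
The subgroup $\iota(\cO_F^\times)$ has index $2$ in $\cK$, and $\cK\cap\cK_f$ has index $|\Ker(\xi_c|k)|$ in $\cK$. If $c$ is admissible, then $\cK_f=\cK$.
\end{lemma}

\begin{proof}
The elements of $\cK$ have unramified \'etale part, and those with trivial \'etale part form $\iota(\cO_F^\times)$. By Lemma \ref{l:descent}, some $x\in\cK_f$ has nontrivial unramified \'etale part. Its restriction to $F'$ lies in $\iota\alpha(B_f(F'))$, so $x\in\cK$. Hence $\cK$ is generated by $x$ and $\iota(\cO_F^\times)$, while $\cK\cap\cK_f$ is generated by $x$ and $\iota\alpha(B_f(F))$. Now apply Lemma \ref{l:descent}.
\end{proof}

Let $f_1,\dots,f_4$ have sum zero and admissible residues $c_j$. For $x,x'\in\cK$ lift $x$ to Kummer classes $z_j\in\coh^1(F,E_{f_j}[4])$, and put
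$$D(x,x'):=\langle D(z),x'\rangle .$$
Other lifts change $D(z)$ by an element of $\cK$, so this is a well defined bilinear form. It is continuous, since $z\mapsto D(z)\bmod\cK$ is a continuous map from a compact group to a discrete one.

We shall only use \emph{global} quadruples. By this we mean that $F=K_v$, that $b,f_j\in K$, and that there is a nonempty finite set $S\not\ni v$ of places such that $f_i+f_j\in\wp K_w$ for $w\in S$ and the curves have good reduction outside $S\cup\{v\}$.

\begin{lemma}\label{l:D}
The form $D$ is alternating. Let $\nu\in k'$ represent $\partial x$, and define $s_j\in k'$ by $\xi_{c_j}(s_j)=\nu$. Then for $\delta'\in\cO_F^\times$ we have
$$D(x,\iota\delta')=\Tr_{k/\FF_2}\Big(\partial\delta'\sum_j\tc_js_j^2\Big).$$
\end{lemma}

\begin{proof}
For the formula we need the polar part of $D(z)^{\et}$, which may be computed over $F'$. There $x=\iota\delta$ with $\partial\delta=\nu$. Choose $P_j\in B_{f_j}(F')$ with $\alpha(P_j)=\delta$, and let $z_j$ be the class of $V(P_j)$. It comes from the kernel $C_j$ of the isogeny $2\circ\mathrm{Frob}\colon E_{f_j}\to B_{f_j}$. The group $C_j$ has \'etale quotient $\ZZ/2$, in whose cohomology the class of $P_j$ is $\beta(P_j)$. On the fibre product of the $C_j$, the sum map followed by $M\to\ZZ/2$ is the sum of these quotient maps. So $D(z)^{\et}=\sum\beta(P_j)$, which has residue $\sum\tc_js_j^2$ by Lemma \ref{l:descent}.

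Now let $Z\in\coh^1(K,M)$ be Kummer outside $S$. By Lemma \ref{l:exact} and global duality, the localizations at $v$ of such classes are dense in $\cK$, and $Z$ lifts to classes $Z_j\in\coh^1(K,E_{f_j}[8])$ which are Kummer outside $S$. Write $Z_j=Z_1+2d_j$ at the places of $S$. Reciprocity gives $\langle Z_j,Z_j\rangle_S=0$, so
$$\langle Z,d_j\rangle_S\equiv\langle d_j,d_j\rangle_S\equiv0\pmod2 .$$
By (D1), $\langle D(Z_1,\dots,Z_4),Z\rangle_S=0$. Reciprocity and (D2) now give $D(x,x)=0$ for $x=\loc_vZ$, and hence for all $x\in\cK$.
\end{proof}

\subsection{Character sums}
Assume $\lambda\neq0$, and regard $c$ as a variable. Let $\Omega$ be the splitting field of $\xi_c$ over $\bar k(c)$, and let $e_1,e_2$ be a basis of its group of roots $U\simeq\FF_2^2$.

\begin{lemma}\label{l:galois}
\begin{enumerate}
\item $\Gal(\Omega/\bar k(c))=S_3$. If $\lambda\neq1$, the quadratic subfield is ramified at $c=\lambda$.
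\item If $(\nu_1,\nu_2)\in\bar k^2$ is not in $\{0,\lambda\}^2$, then $\tc(\nu_1e_1^2+\nu_2e_2^2)\notin\wp\Omega$.
\item Let $\rho\geq1$, let $\nu_1,\nu'_1,\dots,\nu_\rho,\nu'_\rho$ be linearly independent in $\bar k/\FF_2\lambda$ over $\FF_2$, and let $\xi_c(s_i)=\nu_i$. Then $\tc\sum\nu'_is_i^2$ does not lie in $\bar k[c]+\wp\,\Omega(s_1,\dots,s_\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero root $e$ satisfies $\tc=(1+(1+\lambda)e)/(e+e^3)$. This function of $e$ has degree $3$, with one simple and one double pole. If $\lambda\neq1$ it has one simple and one double zero. This proves (1).

For $\nu\notin\{0,\lambda\}$ the equation $\xi_c(s)=\nu$ reads $c=(\nu+s+s^2+\lambda s^4)/(s^2+s^4)$. The right hand side has degree $4$, so there is no solution in $\bar k(c)$. Since $\coh^1(S_3,U)=0$, Kummer theory embeds $\bar k/\FF_2\lambda$ in the group of $S_3$-equivariant homomorphisms from the absolute Galois group of $\Omega$ to $U$. Write this embedding $\nu\mapsto\psi_\nu$. The module $U$ is absolutely simple, so independent $\psi_\nu$ are jointly surjective. By \eqref{e:identity}, for a root $e\neq0$ the Artin--Schreier character of $\tc e^2\nu$ is $\psi_\nu$ followed by $U\to U/\FF_2e$. This gives (2).

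If (3) failed, the automorphism $s_1\mapsto s_1+e$ would show that $\tc e^2\nu'_1$ lies in $\wp\,\Omega(s_1,\dots,s_\rho)$. This contradicts the joint surjectivity of $\psi_{\nu'_1},\psi_{\nu_1},\dots,\psi_{\nu_\rho}$.
\end{proof}

Let $X\subset k$ be the set of admissible elements. By (1) and Weil's bound, $|X|=|k|/3+O(|k|^{1/2})$, and for $\lambda\neq1$ and $\mu\in k$ we have
\begin{equation}\label{e:sign}
\sum_{c\neq\lambda}(-1)^{\dim\Ker(\xi_c|k)+\Tr\mu c}=O(|k|^{1/2}).
\end{equation}

\begin{corollary}\label{c:weil}
Let $A\subset\cK$ be a finite subspace on which $\partial$ is injective, and let $0\neq\bt\in\bigwedge^2A$. There is a function $\phi\colon X\to\FF_2$ such that $D(\bt)=\sum_j\phi(c_j)$ for every global quadruple, and
$$\Big|\sum_{c\in X}(-1)^{\phi(c)+\Tr\mu c}\Big|\leq C^{\dim A}|k|^{1/2}\qquad(\mu\in k),$$
where $C$ is an absolute constant.
\end{corollary}

\begin{proof}
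Choose a symplectic basis adapted to the hyperplane $\iota(\cO_F^\times)$. Then $\bt=\sum_{i\le\rho}x_i\wedge x'_i$, where the $2\rho$ vectors are independent and all except possibly $x_1$ lie in that hyperplane. Represent their images under $\partial$ by $\nu_i,\nu'_i$, so that only $\nu_1$ can lie outside $k$. In that case its conjugate is $\nu_1+\lambda$, and we choose $\theta_1\in k'$ with conjugate $\theta_1+1$. Put $\theta_i=0$ in all other cases.

For $c\in X$ the equation $\xi_c(s_i+\theta_i)=\nu_i$ has coefficients in $k$ and a unique root $s_i\in k$. Put $\phi(c)=\Tr(\tc\sum\nu'_is_i^2)$. Since $\sum\tc_j=0$, Lemma \ref{l:D} gives the first claim.

The indicator function of $X$ is a class function on $S_3$. So the sum is a bounded combination of sums over the curve with coordinates $(c,s_1,\dots,s_\rho)$, twisted by characters of $S_3$. By Lemma \ref{l:galois}(3), the additive character stays geometrically nontrivial on the $S_3$-cover. The function field of that cover is a compositum of $O(\rho)$ extensions of $\bar k(c)$ of bounded degree and genus. So all genera and degrees involved are $2^{O(\rho)}$, and Weil's bound applies.
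\end{proof}

\section{Equidistribution of Selmer groups}\label{s:equi}

Fix $N\geq2$ and put $\ell=\log d$. Probabilities refer to the uniform measure on $\cE_d$. Implied constants may depend on $q$ and $N$.

\subsection{The cells}

\subsubsection{Typical triples}
Let $k_w$ be the residue field at a place $w$. Write $v_w(h)$ for the valuation of $h$, with the convention $v_\infty(h)=d-\deg h$. Put
$$n_w:=\max\{4v_w(h),\ 1+\ord_w(\dlog g)\}.$$
By \eqref{e:etale}, the \'etale part of a Kummer class at $w$ has a representative with a pole of order at most $n_w$. Over an extension of $K_w$ the bound is multiplied by the ramification index.

Let $w\nmid gg'$ be a simple prime factor of $h$ of degree at least $2$, where $g'=dg/dt$. With $\pi=h/g(w)^{1/4}$, the elements $b$ and $f$ have the shape \eqref{e:normal}, with parameters $\lambda_w\neq0$ and $c_w$. For fixed $(g,h)$ the $c_w$ are independent and uniform, because $a$ is uniform modulo $h^2$. We call such a prime \emph{regular} if $c_w\neq\lambda_w$.

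The following conditions hold with probability $1-o(1)$.
\begin{enumerate}
\item[(T1)] The polynomial $g$ is not a square, and $gh$ has at most $3\ell$ prime factors.
\item[(T2)] $\sum n_w\deg w\leq\ell$, the sum being over $\infty$ and the non-regular primes of $gh$.
\item[(T3)] There are regular primes $v_1,\dots,v_N$ with degrees in $[\ell^3,\ell^4]$, and a regular prime $v_0$ with degree in $[\ell^7,\sqrt d]$ and divisible by $2^N$, such that all $c_{v_i}$ are admissible.
\end{enumerate}
Conditions (T1) and (T3) follow from the usual second moment estimate for the number of prime factors, since $\sum1/m$ tends to infinity over each range of degrees and $|X|\sim|k|/3$. For (T2), note that $n_w=0$ at a simple prime of $g$ not dividing $h$, and that $g'$ is the square of a uniformly distributed polynomial. So a prime $w$ contributes with probability $O(|k_w|^{-2})$, each $n_w$ has an exponential tail, and the sum has bounded expectation.

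\subsubsection{Definition of the cells}
Take for the $v_i$ the first primes satisfying (T3) in a fixed ordering. Choose a prime $u\nmid g$, depending only on $g$, which divides the derivative of no nonconstant squarefree divisor of $g$. Only $d^{O(1)}$ primes are excluded, so we can take $\deg u=O(\ell)$. Let $\Sigma$ consist of $\infty$, $u$ and the primes of $gh$ other than the $v_i$.

For a simple prime factor $v$ of $h$, let $W_v$ be the group of fractions $r/v$ with $\deg r<\deg v$ which lie in $\wp K_w$ for all primes $w\neq v$ of $ghu$. They also lie in $\wp K_\infty$. The residue identifies $W_v$ with a subgroup of $k_v$ of index at most $2^{3\ell+1}$.

The \emph{cell} of $(h,a,g)$ is the set of triples $(h,a+h^2\sum_{i=0}^Nf_i,g)$, with $f_i\in W_{v_i}$, for which all $c_{v_i}$ are admissible. The cells partition the triples satisfying (T1)--(T3). Each cell is a product $X_0\times\dots\times X_N$, where $X_i$ is the set of admissible elements in a coset of $W_{v_i}$. By the bound on the index, with probability $1-o(1)$ we also have
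\begin{enumerate}
\item[(T4)] $|X_i|\geq|k_{v_i}|^{9/10}$ for all $i$.
\end{enumerate}
Write $E^a$ for $E_{a/h^2}$. For each $w\in\Sigma$ choose an additive right inverse of $\wp$ on $\bigoplus W_{v_i}$ with values in $K_w$. It identifies all curves $E^a$ of a cell over $K_w$.

\subsection{The Lagrangians}\label{su:lagr}
Fix a cell. Let $K_N=K\kappa$, where $\kappa/\FF_q$ has degree $2^N$, and put
$$\Gamma=\Gal(K_N/K),\qquad \Lambda=\ZZ/2^N,\qquad R=\Lambda[\Gamma],\qquad K_{N,w}=K_N\otimes_KK_w .$$
Over $R$, flat modules are free and injective. By Lemma \ref{l:exact} and Shapiro's lemma, the module $\coh^1(K_N,E^a[2^N])$ is flat, and so is
$$H:=\bigoplus_{w\in\Sigma}\coh^1(K_{N,w},E^a[2^N]).$$
The module $H$ and its subgroup of Kummer classes do not depend on $a$.

\subsubsection{The local conditions}
The Pontryagin dual of the units of $K_{N,w}$ modulo squares is the group of polar parts with odd exponents, in a uniformizer of $K_w$. We define a finite $\Gamma$-stable $\kappa$-subspace $\Pi_w$ of this group.

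If $w\neq u$ is regular, $\Pi_w$ is spanned by the $\tc e^2/\pi$, where $e$ runs over the roots of $\xi_c$ in $k_w\otimes\kappa$, and by one simple polar part $\theta_w$ over $K_w$ with $[\theta_w,g)\neq0$. We choose $\theta_w$ in terms of $g$ and $w$ only. For the other $w\in\Sigma$, the space $\Pi_w$ consists of all polar parts of order at most $n_w$.

In both cases $\Pi_w$ contains the polar parts of the \'etale parts of all Kummer classes. So $\iota$ maps its annihilator $\bar\cS_w$ to Kummer classes. By the normal basis theorem, $\bar\cS_w$ is a product of copies of $\FF_2[\Gamma]$. It does not contain $g$, which is the only nontrivial $\Gamma$-invariant element of $\Ker\iota$. Hence $\iota$ is injective on $\bar\cS_w$.

Lift a topological basis of $\bigoplus\iota\bar\cS_w$ to Kummer classes in $H$. We obtain an open isotropic submodule $\cS\subset H$ which is a product of copies of $R$. Then
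$$Y:=\cS^\perp/\cS$$
is a finite free $R$-module with a perfect $\Gamma$-invariant symmetric pairing. The reduction of $\cS^\perp$ modulo $2$ consists of the classes whose \'etale part has its polar parts in the $\Pi_w$. Let $\Rel(a)\subset\coh^1(K_N,E^a[2^N])$ be the group of classes which are Kummer outside $\Sigma$ and lie in $\cS^\perp$ at $\Sigma$.

\begin{proposition}\label{p:lagr}
The group $\Rel(a)$ maps isomorphically onto a Lagrangian $\cL(a)\subset Y$, which is free over $R$ of rank $r=O(\ell)$. Its reduction modulo $2$ is constant on the cell. The $\cL(a)$ have a common Lagrangian complement $\cG$ which is an $R$-submodule.
\end{proposition}

\begin{proof}
Replace $\cS^\perp$ by $\cS$ in the definition of $\Rel(a)$. We claim that the resulting group is zero. Otherwise it contains a nonzero invariant class killed by $2$, that is, a class $z\in\coh^1(K,M)$. The class $z^{\et}$ is unramified everywhere and trivial at $\infty$, so $z=\iota\delta$. The local conditions let us take for $\delta$ a squarefree divisor of $g$. At $u$ they say that $\dlog\delta$ or $\dlog g\delta$ vanishes. By the choice of $u$ we get $z=0$, which proves the claim.

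By global duality, $\cL(a)\simeq\Rel(a)$ is Lagrangian, and we have an exact sequence
$$0\to\Rel(a)\to\coh^1(K_N,E^a[2^N])\to\cS^\vee\oplus\bigoplus_{w\notin\Sigma}\big(E^a(K_{N,w})/2^N\big)^\vee\to0,$$
where ${}^\vee$ is the Pontryagin dual. For $w\notin\Sigma$, a class in $\coh^1(K_w,M)$ which becomes Kummer over $K_{N,w}$ is Kummer. This follows from Lang's theorem at good places and from Lemma \ref{l:constant} at the $v_i$. By duality, the norm maps $E^a(K_{N,w})/2$ onto its invariants, so this module is a product of copies of $\FF_2[\Gamma]$. As there is no $2$-torsion, the last term of the sequence is free over $R$.

Thus $\Rel(a)$ is free, and $\Rel(a)/2$ is the corresponding subgroup of $\coh^1(K_N,M)$. This subgroup does not depend on $a$, by Lemmas \ref{l:norm} and \ref{l:constant}. Its $\Gamma$-invariants have dimension at most $|\Sigma|+1+\sum\dim\Pi_w^\Gamma=O(\ell)$.

Fix $a_0$ in the cell and a basis $y_1,\dots,y_r$ of $\cL_0:=\cL(a_0)$. Choose $y_i^*\in Y$ such that the $\gamma y_i^*$ are dual to the $\gamma y_i$. If $\gamma^2=1$, then $\langle x,\gamma x\rangle$ is even for all $x$. For $\gamma=1$ this is Lemma \ref{l:exact}(2). For $\gamma\neq1$ use also $\langle x,(1+\gamma)x\rangle=\langle\cor x,\cor x\rangle$. So we can write $\langle y_i^*,\gamma y_j^*\rangle=n_{ij\gamma}+n_{ji\gamma^{-1}}$. Replace $y_i^*$ by $y_i^*-\sum n_{ij\gamma}\gamma y_j$. The new elements span a Lagrangian complement of $\cL_0$, and hence of every $\cL(a)$.
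\end{proof}

For $y\in\cL_0$ let $z_a(y)$ be the element of $\cL(a)$ in $y+\cG$. Then
\begin{equation}\label{e:graph}
z_a(y_i)=y_i+\sum_{j,\gamma}m_{ij\gamma}(a)\,\gamma y_j^*,\qquad m_{ij\gamma}=-m_{ji\gamma^{-1}}\in2\Lambda .
\end{equation}
Let $I$ contain one triple from each orbit of size two of the involution $(i,j,\gamma)\mapsto(j,i,\gamma^{-1})$.

\subsection{Separation at $v_0$}
Let $1\leq n\leq N$, and let $f_i\in W_{v_i}$ be nonzero for $1\leq i<n$. Put
\begin{equation}\label{e:L}
L=K_N(\wp^{-1}f_1,\dots,\wp^{-1}f_{n-1}),\qquad G=\Gal(L/K_N)\simeq(\ZZ/2)^{n-1}.
\end{equation}
We have $\Gal(L/K)=\Gamma\times G$. The places above $\Sigma$ split completely in $L/K_N$, and $v_0$ splits completely in $L/K$. Let $\Rel_L(a)\subset\coh^1(L,M)$ consist of the classes which are Kummer for $E^a$ outside $\Sigma$ and whose \'etale parts have polar parts in $\Pi_w^{|G|}$ above each $w\in\Sigma$.

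\begin{proposition}\label{p:sep}
With probability $1-o(1)$ the cell has the following property.
\begin{enumerate}
\item[\rm(T5)] For every $a$ in the cell, every field \eqref{e:L} and every place $x$ of $L$ above $v_0$, the map $\partial\circ\loc_x$ is injective on $\Rel_L(a)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We shall sum over all possible $v_0$ and all fields $L$ defined by fractions $r_i/v_i$ with $\deg v_i\leq\ell^4$. There are $\exp O(\ell^4)$ such fields, each of genus $O(\ell^4)$. Write $h=v_0h_1$, and first fix $g$, $h_1$, $L$ and $m=\deg v_0$, compatibly with (T1)--(T3). Call a prime of $h_1$ \emph{large} if its degree exceeds $\ell^5$. Large primes are regular by (T2).

\emph{Step 1: a group independent of $v_0$ and $a$.} Let $\cW\subset\coh^1(L,M)$ consist of the classes $z$ with the following properties.
\begin{itemize}
\item At each place not above $gh_1u\infty$, the class $z$ becomes $\iota$ of a unit over an unramified extension.
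\item Above the large primes, $z^{\et}$ has at most simple poles.
\item Above any other place $w$ of $gh_1u\infty$, its poles have order at most $2n_w$.
\end{itemize}
Then $\Rel_L(a)\subset\cW$. The places of the third kind satisfy $\sum n_w\deg w=O(\ell^6)$. Hence the classes of $\cW$ with no pole above the large primes form a group of order $\exp O(\ell^6)$. Indeed, this bounds the number of possible \'etale parts, and a class with trivial \'etale part is $\iota\delta$, where $\delta$ has even valuation outside $O(\ell)$ given places.

Let $0\neq z\in\cW$. Over $L(\wp^{-1}z^{\et})$, which has genus $O(d)$, we have $z=\iota\delta$. The forms $\dlog\delta$ and $\dlog g\delta$ are nonzero and have polar divisors of degree $O(d)$. If $\partial\loc_xz=0$, one of them vanishes above $x$. So this happens for at most $O(d)$ primes $v_0$.

\emph{Step 2: patterns.} For a large prime $w$ choose a basis $e_1,e_2$ of the roots of $\xi_{c_w}$ in $\bar k_w$. Frobenius acts on it by some $\sigma_w\in\mathrm{GL}_2(\FF_2)$. The pair $\eta_w=(\tc e_1^2/\pi,\tc e_2^2/\pi)$ lies in the two-dimensional $k_w$-space $A_w$ of pairs of simple polar parts over $\bar k_w$ on which Frobenius acts by $\sigma_w$. The polar part of an element of $\Rel_L(a)$ at a place above $w$ is a $\kappa$-linear combination of $\theta_w$ and the two entries of $\eta_w$.

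A \emph{pattern} is a choice of all the $\sigma_w$ and of all the coefficients of these entries. There are $\exp O(\ell)$ patterns. A pattern defines an additive map $p$ from $A=\prod A_w$ to tuples of polar parts, taken modulo the $\kappa\theta_w$. Let $\cW_p\subset\cW$ consist of the classes whose polar parts above the large primes lie in $p(A)$. It does not depend on $v_0$ or $a$, and
\begin{equation}\label{e:Wp} |\cW_p|\leq|p(A)|\exp O(\ell^6). \end{equation}

\emph{Step 3: varying $v_0$.} Call $v_0$ exceptional if, for some $L$, $p$ and $x$, the map $\partial\loc_x$ kills more than $q^{-m/2}|\cW_p|$ nonzero elements of $\cW_p$. By Step 1 there are at most $q^{m/2}\exp O(\ell^4)$ exceptional primes of degree $m$. Summing over $h_1$ and $m$, the probability that $v_0$ is exceptional is at most $\sum_{m\geq\ell^7}q^{-m/2}\exp O(\ell^4)=o(1)$.

\emph{Step 4: varying $a$.} Let $v_0$ be non-exceptional, and suppose that $\partial\loc_x$ has a nonzero kernel on $\cW_p$. The kernel has order at most $2q^{-m/2}|\cW_p|$. Let $A'\subset A$ be the preimage under $p$ of its polar parts. By \eqref{e:Wp}, the index of $A'$ is at least $q^{m/3}$. If (T5) fails with this pattern, then $(\eta_w)\in A'$. This condition involves only the $c_w$ at large primes, which are constant on the cell.

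The characters of $A_w$ have the form $(-1)^{\Tr\tc(\nu_1e_1^2+\nu_2e_2^2)}$ at $\eta_w$. Sum such a character over the triples $(c,e_1,e_2)$ of Frobenius type $\sigma_w$. By Lemma \ref{l:galois}(2) and Weil's bound, the result is $O(|k_w|^{1/2})$, except for at most four characters, for which it is $O(|k_w|)$. Expand the indicator function of $A'$ in characters and use the independence of the $c_w$. The probability that $(\eta_w)\in A'$ for some choice of bases is then at most
$$\big(q^{-m/3}+q^{-\ell^5/2}\big)\exp O(\ell).$$
This remains $o(1)$ after summing over $v_0\mid h$, $L$, $x$ and $p$.
\end{proof}

\subsection{The equidistribution theorem}

\begin{mytheorem}\label{t:equi}
On a cell satisfying {\rm(T1)--(T5)}, the distribution of $(m_{ij\gamma}(a))_I$ is at total variation distance $o(1)$ from the uniform distribution on $(2\Lambda)^I$, uniformly in the cell.
\end{mytheorem}

\begin{proof}
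The group $(2\Lambda)^I$ has $\exp O(\ell^2)$ characters. So it suffices to show that every nontrivial character has mean $O(\exp(-\varepsilon\ell^3))$ for some fixed $\varepsilon>0$. Such a character gives a function
$$\Phi(a)=\exp\Big(\frac{2\pi\sqrt{-1}}{2^{n+1}}\sum_I\omega_{ij\gamma}m_{ij\gamma}(a)\Big),$$
where $1\leq n<N$ and the integers $\omega_{ij\gamma}$ are not all even.

\emph{Step 1: cubes.} Fix the coordinates in $X_n,\dots,X_N$. Choose a pair of elements of $X_i$ for each $1\leq i<n$. For $c\in X_0$ we get a cube of points $a^\epsilon$ of the cell, indexed by $\epsilon\in\{0,1\}^{n-1}$. Put $\Theta(c)=\prod_\epsilon\Phi(a^\epsilon)^{(-1)^{|\epsilon|}}$. Repeated use of the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:CS}
|\mathbb E\,\Phi|^{2^{n-1}}\leq\mathbb E_{\rm pairs}\,\big|\mathbb E_{c\in X_0}\Theta(c)\big|.
\end{equation}
By (T4), the choices in which some pair has equal entries contribute $O(q^{-9\ell^3/10})$. Fix a choice with distinct entries. The differences $f_i\in W_{v_i}$ define a field $L$ as in \eqref{e:L}. Over $L$ each curve of the cube becomes isomorphic to $E=E^{a^0}$, of which it is the twist by a character $\chi_\epsilon$ of $G$.

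\emph{Step 2: interpolation over $L$.} The local cohomology of $L$ above $\Sigma$ is a sum of $|G|$ copies of $H$. The chosen inverses of $\wp$ single out one copy, and we write $\loc$ for the localization in it. Let $\tilde\cG\subset H$ be the preimage of $\cG$. Impose $\tilde\cG$ in each copy and the Kummer conditions elsewhere. These conditions are self-dual.

Their Selmer group is zero. Indeed, a $G$-invariant element killed by $2$ descends to $K_N$. It is still Kummer outside $\Sigma$, by Lang's theorem and Lemmas \ref{l:norm} and \ref{l:constant}. So it lies in $\cL(a^0)\cap\cG=0$.

By global duality, for $y\in\cL_0$ there is a unique $Z(y)\in\coh^1(L,E[2^N])$ which is Kummer outside $\Sigma$, lies in $y+\tilde\cG$ in the chosen copy, and lies in $\tilde\cG$ in the others. The map $Z$ is $R$-linear. Corestriction to $K_N$ for the curve $E^{a^\epsilon}$ sends $Z(y)$ to $z_{a^\epsilon}(y)$, so
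$$\langle z_{a^\epsilon}(y),y'\rangle=\sum_{\sigma\in G}\chi_\epsilon(\sigma)\langle\loc\sigma Z(y),y'\rangle\qquad(y'\in\cL_0).$$
Let $\sigma_0\in G$ be the element moving every $\wp^{-1}f_i$, with $\sigma_0=1$ if $n=1$. Then
\begin{equation}\label{e:cube}
\sum_\epsilon(-1)^{|\epsilon|}\langle z_{a^\epsilon}(y),y'\rangle=2^{n-1}\langle\loc\sigma_0Z(y),y'\rangle .
\end{equation}
The reduction $\bar Z(y)\in\Rel_L(a^0)$ does not depend on $c$, by Lemma \ref{l:constant} and uniqueness. The classes $\sigma\bar Z(y_i)$, for $\sigma\in\Gamma\times G$ and $1\le i\le r$, are linearly independent, as their components above $\Sigma$ show.

\emph{Step 3: four values of $c$.} Let $c_1,\dots,c_4\in X_0$ have sum zero. They define a global quadruple at $v_0$. Let $Z_j(y)$ be the corresponding classes, reduced modulo $4$, and put $D=D(Z_1(y),\dots,Z_4(y))$. By (D1) and (D2), the class $D$ lies in the reduction of $\tilde\cG$ above $\Sigma$, and it is Kummer away from $\Sigma\cup\{v_0\}$.

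Apply reciprocity to $\sigma_0D$ and $\bar Z(y')$. Since $\tilde\cG$ is isotropic, we get, for a fixed place $x$ above $v_0$,
$$\langle\loc\sigma_0D,y'\rangle=\sum_{\sigma\in\Gamma\times G}D\big(\loc_x\sigma\sigma_0\bar Z(y),\ \loc_x\sigma\bar Z(y')\big).$$
Together with \eqref{e:cube} and (D1), this gives
\begin{equation}\label{e:four}
\Theta(c_1)\overline{\Theta(c_2)\Theta(c_3)}\Theta(c_4)=(-1)^{D(\bt)},
\end{equation}
where
$$\bt=\sum_I\omega_{ij\gamma}\sum_{\sigma\in\Gamma\times G}\loc_x\sigma\sigma_0\bar Z(y_i)\wedge\loc_x\sigma\gamma\bar Z(y_j).$$
By (T5), the $\loc_x\sigma\bar Z(y_i)$ form a basis of a space of dimension $O(\ell)$ on which $\partial$ is injective. By the definition of $I$, the terms of $\bt$ involve distinct unordered pairs of distinct basis vectors. Hence $\bt\neq0$.

\emph{Step 4: conclusion.} Put $k=k_{v_0}$, and take $\phi$ from Corollary \ref{c:weil}. Extend $\Theta$ and $\Psi=(-1)^\phi$ by zero from $X_0$ to $k$, and normalize Fourier transforms as means over $k$. Equation \eqref{e:four} and Parseval's identity give
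$$|\hat\Theta(0)|^4\leq\sum_\mu|\hat\Theta(\mu)|^4=\sum_\mu|\hat\Psi(\mu)|^4\leq\max_\mu|\hat\Psi(\mu)|^2 .$$
The indicator function of a coset is an average of characters times signs. So Corollary \ref{c:weil} bounds the right hand side by $|k|^{-1}\exp O(\ell)$. By (T4),
$$\big|\mathbb E_{c\in X_0}\Theta(c)\big|\leq|k|^{1/10-1/4}\exp O(\ell).$$
Since $|k|\geq q^{\ell^7}$, the required bound follows from \eqref{e:CS}.
\end{proof}

\section{The Birch and Swinnerton-Dyer conjecture}

We now deduce Theorem \ref{t:main}, retaining the notation of Section \ref{s:equi}.

\subsection{Random Lagrangians}
Choose the $m_{ij\gamma}$ with index in $I$ independently and uniformly in $2\Lambda$. Set $m_{ii\gamma}=0$ when $\gamma^2=1$. Formula \eqref{e:graph} then defines a map $z\colon\cL_0\to Y$ whose image is a Lagrangian $\cL$.

Let $\varphi\in\Gamma$ be the Frobenius, and put $\tau=\varphi-1$ and $\Nm=\sum_\gamma\gamma$. The module $Y^\Gamma=\Nm Y$ carries the perfect pairing $(\Nm x,\Nm x')=\langle\Nm x,x'\rangle$. Inside it, $\cL^\Gamma$ is the graph of the matrix $m^0=(\sum_\gamma m_{ij\gamma})_{i,j}$, which is uniform among the alternating matrices with entries in $2\Lambda$.

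\begin{lemma}\label{l:random}
Let $\cF\subset Y$ be an isotropic $R$-submodule, and let $\cF_0\supset\Nm\cF$ be an isotropic direct summand of $Y^\Gamma$. Put $S=\cL^\Gamma\cap\cF_0$, and let $n\geq2$, $j\geq0$ satisfy $n+j<N$.
\begin{enumerate}
\item The probability that $S$ contains $(\ZZ/2^n)^2$ is at most $\varepsilon_n$, where $\varepsilon_n$ depends only on $n$ and tends to $0$.
\item The probability that $S$ does not contain $(\ZZ/2^n)^2$, and that there is $x\in\cL\cap\cF$ with $\tau x\in\Nm\cF$ of order at least $2^{N-j}$, is at most $2^{2(n+j)+2-N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $U_i\subset\cL_0^\Gamma/2$ be the image of the set of $y\in\cL_0^\Gamma$ with $z(y)\in\cF_0+2^iY^\Gamma$. These spaces decrease, and $U_i$ depends only on $m^0\bmod2^i$. The event in (1) implies $\dim U_n\geq2$.

Condition on $m^0\bmod2^i$, where $1\le i<N$. For each vector of a basis of $U_i$, choose a lift $y'$ and an element $x'\in\cF_0$ congruent to $z(y')$ modulo $2^i$. The formula $2^{-i}(z(y),x')\bmod2$ defines a bilinear form on $U_i$ whose left kernel contains $U_{i+1}$. As the next digit of $m^0$ varies, this form is a fixed form plus a uniform alternating form. So a given nonzero vector lies in the left kernel with probability at most $2/|U_i|$, and the expectation of $|U_2|$ is at most $3$. Moreover, if $\dim U_i\geq2$, then $U_{i+1}\neq U_i$ with probability at least $1/2$. These two facts prove (1).

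(2) Condition on all coordinates except $m_{ii\varphi}=-m_{ii\varphi^{-1}}$, for $1\leq i\leq r$. This fixes $m^0$ and $S$. We may assume that $2^nS$ is cyclic, and that its subgroup of order $2^{N-n-j}$ has a generator $v\in\Nm\cF$. Write
$$v=\Nm x'=\Nm z(y),\qquad x'\in\cF,\quad y\in\cL_0 ,$$
with $x'$ and $y$ independent of the remaining variables.

If the event occurs, then after replacing $x$ by a multiple we have $\tau x=v$. Kolyvagin's operator $\Delta=\sum_{0\le i<2^N}i\varphi^i$ satisfies $\tau\Delta=-\Nm$. Hence $x+\Delta z(y)\in\cL^\Gamma$. The element $x'$ is orthogonal to $\cL^\Gamma$, because $v\in\cL^\Gamma$. It is also orthogonal to $x$. So
\begin{equation}\label{e:height} \langle\Delta z(y),x'\rangle=0 .\end{equation}
Write $\Nm y=\sum r_i\Nm y_i$ with $r_i\in\Lambda$. Some $r_i$ has valuation $n+j$. Adding $\mu$ to $m_{ii\varphi}$ adds $\mu(\varphi-\varphi^{-1})y_i^*$ to $z(y_i)$. Since $\Delta(\varphi-\varphi^{-1})=-2\Nm$, it adds $-2\mu r_i^2$ to the left hand side of \eqref{e:height}. As $\mu$ is uniform in $2\Lambda$, the bound follows.
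\end{proof}

\subsection{The order of vanishing}

\subsubsection{Frobenius on the Selmer group}
Let $E=E^a$, with $g$ not a square, and put $\cT=\varprojlim_n\Sel_{2^n}(E/K\bar\FF_q)$. We use the following standard fact. The $\ZZ_2$-module $\cT$ is free of finite rank, and
\begin{equation}\label{e:order}
\ord_{s=1}L(E,s)=\text{the multiplicity of the eigenvalue $1$ of Frobenius on $\cT\otimes\QQ$}.
\end{equation}
Here multiplicity refers to the characteristic polynomial.

Let us recall why this holds. Let $\mathcal X/\FF_q$ be the minimal elliptic surface of $E$. By \cite[II.5.5]{Ill}, the flat cohomology $\coh^2(\mathcal X_{\bar\FF_q},\QQ_2(1))$ is the part of crystalline cohomology on which the absolute Frobenius acts as $2$. So the multiplicity of the eigenvalue $1$ on it is the order of the pole of $\zeta(\mathcal X,s)$ at $s=1$; see \cite{Mil}. Now compare the Kummer sequences of $\mathcal X$ and $E$, using the Shioda--Tate formula and the identification of the Brauer group with the Tate--Shafarevich group. This identifies $\cT\otimes\QQ$ with the orthogonal complement of the zero section and the fibre components. These classes account for the difference between the two orders \cite{Tate}.

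\begin{mytheorem}\label{t:rank}
The proportion of triples in $\cE_d$ with $\ord_{s=1}L(B_{h,a,g},s)\geq2$ tends to $0$.
\end{mytheorem}

\begin{proof}
The curves $B_{h,a,g}$ and $E=E^a$ have the same $L$-function. The geometric component group of $E$ has order at most $\max(4,v_w(g))$ at a prime $w$, and at most $\max(4,4d-\deg g)$ at $\infty$. So $2^e$ kills the $2$-parts of all these groups outside a set of upper density $\delta_e$, where $\delta_e\to0$ as $e\to\infty$.

Assume that $2^e$ has this property. By Lang's theorem (see \cite[I.3.8]{ADT}), if a local class becomes Kummer over an unramified extension, then $2^e$ times it is Kummer. Likewise, $2^e$ times a Kummer class over $K_w$ is the norm of a Kummer class over $K_{N,w}$.

Put $e'=2e+1$. Fix $n\ge2$ and $N>2n+2e'$, and consider a cell satisfying (T1)--(T5). Let $\cF\subset Y$ and $\cF_0\subset Y^\Gamma$ be the images of the Kummer classes over the $K_{N,w}$ and over the $K_w$, for $w\in\Sigma$. They are constant on the cell. The module $\cF_0$ is free over $\Lambda$, because $E(K_w)[2]=0$ and $\cS^\Gamma$ is a product of copies of $\Lambda$. So the hypotheses of Lemma \ref{l:random} hold.

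Let $\cL$ be obtained from $\cL(a)$ by setting $m_{ii\gamma}=0$ for $\gamma^2=1$. These coordinates are killed by $2$, so $2\cL=2\cL(a)$. By Theorem \ref{t:equi}, Lemma \ref{l:random} applies to $\cL$ with an error $o(1)$.

Suppose that $L(E,s)$ vanishes to order at least $2$. By \eqref{e:order}, there are $x_0,x_1$ forming part of a basis of $\cT$ such that
$$\tau x_0=0,\qquad \tau x_1=\rho x_0,\qquad\rho\in\ZZ_2,$$
where $\tau$ is again Frobenius minus $1$. The group $\cT/2^N$ embeds in $\coh^1(K\bar\FF_q,E[2^N])$. By Lemma \ref{l:exact}, the image of $x_0$ descends to $K$ and that of $x_1$ descends to $K_N$.

If $2^{n+e'}$ divides $\rho$, both classes $2^{N-n-e'}x_i$ descend to $K$. Their multiples by $2^{e'}$ generate a copy of $(\ZZ/2^n)^2$ in $\cL^\Gamma\cap\cF_0$. Otherwise $x=2^{e'}x_1$ lies in $\cL\cap\cF$, and $\tau x=2^{e'}\rho x_0$ lies in $\Nm\cF$ and has order at least $2^{N-n-2e'}$.

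Apply Lemma \ref{l:random} with $j=n+2e'$. The triples of analytic rank at least $2$ have upper density at most
$$\delta_e+\varepsilon_n+2^{4n+4e'+2-N}.$$
Let $N$ tend to infinity, and then $n$ and $e$.
\end{proof}

\subsection{Root numbers and averages}\label{su:end}

\begin{proposition}\label{p:root}
The mean over $\cE_d$ of the root number of $E^a$ tends to $0$.
\end{proposition}

\begin{proof}
Given $g$ and a prime $v\nmid gg'$, the conditions that $v$ be a simple factor of $h$ and that $\lambda_v=1$ determine $h$ modulo $v^2$. So for almost all $(g,h)$, condition (T1) holds and $h$ has a simple prime factor $v\nmid gg'$ with degree in $[\ell^3,\ell^4]$ and $\lambda_v\neq1$.

Let $a$ run through a coset of $h^2W_v$. The local root numbers away from $v$ are constant. At $v$, fix $f'$ with admissible residue $c'$, and let $c\neq c',\lambda$. The Kramer--Tunnell formula, whose proof in characteristic $2$ was completed in \cite{CI}, states that
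$$w(E_{f'})\,w(E_f)=\chi(b)\,(-1)^{\dim E_{f'}(K_v)/\mathrm{norms}} .$$
Here $w$ is the local root number, $\chi$ is the character of $K_v(\wp^{-1}(f+f'))$, the norms are from that field, and $b$ is the discriminant of $E_{f'}$. We have $\chi(b)=(-1)^{\Tr\lambda(c+c')}$. By Lemmas \ref{l:norm} and \ref{l:constant}, the dimension in the formula is $\dim\Ker(\xi_c|k_v)$. So \eqref{e:sign} shows that the mean over the coset is $O(2^{3\ell}|k_v|^{-1/2})=o(1)$.
\end{proof}

\begin{lemma}\label{l:moment}
The mean square over $\cE_d$ of the analytic rank is bounded.
\end{lemma}

\begin{proof}
The analytic rank $r_{\rm an}$ is always $O(d)$, so we may discard the triples in which $g$ is a square. Then $L(E^a,s)=\det(1-q^{1-s}Q)$ for a unitary matrix $Q$ of size at most $12d$. Positivity of the Fej\'er kernel gives
$$d\,r_{\rm an}\leq12d+2\Big|\sum_{0<n<d}(1-n/d)\operatorname{tr}Q^n\Big| .$$
Let $t_w$ be the trace of Frobenius at $w$. By the Euler product and Hasse's bound, the sum equals
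$$O(d)-\sum_{w\nmid h,\ \deg w<d}\Big(1-\frac{\deg w}{d}\Big)\frac{t_w\deg w}{|k_w|}.$$
For fixed $(g,h)$, the number $t_w$ is a constant times $(-1)^{\Tr(a/h^2)(w)}$. These signs are pairwise orthogonal as $a$ varies, because $a$ is uniform modulo any product of two such primes. So the last sum has mean square at most $4\sum(\deg w)^2/|k_w|=O(d^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Part (1) follows from Theorem \ref{t:rank} and Proposition \ref{p:root}.

The Mordell--Weil rank is at most the analytic rank, and equality implies the finiteness of the Tate--Shafarevich group and the leading coefficient formula \cite{Tate,Mil,KT}. Equality is automatic in analytic rank $0$. In analytic rank $1$ it is a theorem of Qiu \cite{Qiu}, valid in every positive characteristic. This proves (2).

By Lemma \ref{l:moment} and the Cauchy--Schwarz inequality, a set of density zero contributes $o(1)$ to either average. So (3) follows from (1) and (2).
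\end{proof}

\end{document}
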